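# Approximation of compact operators in Banach spaces without the approximation property

Claude

*Autonomous unpublished manuscript*

## § 0. Notations

Reinov [10] compares two kinds of approximation by finite rank operators from $Y$ to $X$, for $1\le p\le\infty$:

$$\operatorname{QN}_p(Y,X)=\overline{Y^*\otimes X}^{\,\pi_p},\tag{N}$$

$$\Pi_p(Y,X)=\overline{Y^*\otimes X}^{\,\tau_p}.\tag{T}$$

For a given $X$, he proves that (N) holds for all $Y$ if and only if (T) holds for all $Y$ ([10], 1.8 and 2.1). For a single pair and $p\ne2$, (T) does not imply (N) ([10], 3.5). The 1985 text asserted that (N) implies (T) for a single pair. The 2010 translation replaces that assertion by the one with all $Y$, and leaves the original undecided.

For $p=\infty$ and $Y=X$ this is a well known problem: *if every compact operator in $X$ is a norm limit of finite rank operators, must $X$ have the approximation property?* (See [8], Problem 1.e.9, and [3], Problem 2.7. The closest work, [1] and [14], constructs non-approximable compact operators in particular spaces and records the problem as open.)

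We answer both questions in the negative.

- Each of the spaces $c_0$ and $\ell_r$, $1<r<\infty$, $r\neq2$, has a subspace without the approximation property in which every compact operator is approximable (Theorem 3.2).
- (N) implies (T) for all pairs if and only if $p=2$ (Corollary 3.5).

The spaces come from a Baire category argument. We carry along a tensor which obstructs (T), and show that a finite-dimensional enlargement of the space supplies a required approximating operator while changing this tensor arbitrarily little.

Scalars are real or complex, and subspaces are closed. An $\ell_\infty$-sum always means a $c_0$-sum, and $p'$ is the conjugate exponent. As usual, $(\Pi_p,\pi_p)$ denotes the absolutely $p$-summing operators. An operator $R:Y\to X$ belongs to $\operatorname{QN}_p$ if
$$\|Ry\|\le\|(\nu_i(y))_i\|_p\qquad(y\in Y)\tag1$$
for some $\nu_i\in Y^*$ with $(\|\nu_i\|)\in\ell_p$ (in $c_0$ if $p=\infty$). In this case $\pi_p(R)\le\|(\|\nu_i\|)\|_p$. Thus $\Pi_\infty$ and $\operatorname{QN}_\infty$ are the bounded and the compact operators.

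The topology $\tau_p$ is given by the seminorms $U\mapsto\pi_p(U\Phi)$, where $\Phi$ runs over the compact operators into $Y$. In particular, $\tau_\infty$ is the topology of compact convergence.

The space $W^*\widehat\otimes_{p'}Y$ (see [12]) is the completion of $W^*\otimes Y$ under the norm
$$\|v\|_\wedge=\inf\ \big\|(\|h_i\|)_i\big\|_{p'}\sup_{\|y^*\|\le1}\big\|(y^*(y_i))_i\big\|_p,\tag2$$
the infimum being over finite representations $v=\sum h_i\otimes y_i$. A tensor $v$ generates an operator $W\to Y$ of norm at most $\|v\|_\wedge$. A finite tensor is determined by its operator.

For $A:W_1\to W$ we write $vA=(A^*\otimes 1)v$. Then $\|vA\|_\wedge\le\|v\|_\wedge\|A\|$, and $vA$ is a finite tensor if $A$ has finite rank. For the inclusion of a subspace $X$ we write $v|_X$. By the Hahn–Banach theorem, $v\mapsto v|_X$ maps onto $X^*\widehat\otimes_{p'}Y$.

Finally, every $v\in X^*\widehat\otimes_{p'}Y$ defines a $\tau_p$-continuous functional $U\mapsto\operatorname{trace}Uv$ on $\Pi_p(Y,X)$, with $|\operatorname{trace}Uv|\le\pi_p(U)\|v\|_\wedge$ ([10], 1.1; see also [11]).

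## § 1. Approximation of quasi-$p$-nuclear operators

In this section we form a complete metric space of examples where (T) fails, and prove that (N) holds at a typical point of it.

Fix $1\le p\le\infty$ and $1<r\le\infty$. Let $Z_0$ be the $\ell_r$-sum of a sequence of nonzero finite-dimensional spaces. The following definition isolates what we need from Enflo's method of averaged traces [4].

**1.1. Definition.** A *trace system* consists of a subspace $X_0\subset Z_0$, a Banach space $Y$, an operator $T\in\Pi_p(Y,X_0)$ and tensors $b_n\in Z_0^*\otimes Y$ such that:

1) $\sup_n\|b_n\|_\wedge<\infty$, and $b_nx\to0$ for every $x\in Z_0$;

2) the sequence $(b_n|_{X_0})$ converges in $X_0^*\widehat\otimes_{p'}Y$;

3) $\operatorname{trace}Tb_n=1$ for all $n$.

Such systems are constructed in § 3. Until then one of them is fixed.

Put $Z=(Z_0\oplus Z_0\oplus\cdots)_{\ell_r}$. We identify $Z_0$ with the first copy, and extend functionals on it by zero on the other copies. Both $Z$ and $Z^*$ are separable. Arrange all the finite-dimensional summands of $Z$ in one sequence, and let $P_n$ be the projection onto the first $n$ of them. Then $P_n\to I$ and $P_n^*\to I$ pointwise in norm.

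Finite direct sums of subspaces of $Z$ carry the $\ell_r$-norm. Let $Q_1,Q_2:Z\oplus Z\to Z$ be the coordinate projections. Writing vectors of $Z$ as sequences in $Z_0$, define surjective isometries $\sigma_m:Z\oplus Z\to Z$ by
$$\sigma_m(x,x')=(x_1,\dots,x_m,x'_1,x_{m+1},x'_2,x_{m+2},\dots).$$
As $m\to\infty$,
$$\sigma_m(x,0)\to x\quad(x\in Z),\qquad\|f\sigma_m-fQ_1\|\to0\quad(f\in Z^*).\tag3$$
Moreover, $\sigma_m(x,0)=x$ for $x\in Z_0$, and $b_n\sigma_m=b_nQ_1$.

Let $\mathcal S$ be the set of all subspaces $X$ with $X_0\subset X\subset Z$. Give it the weakest topology in which the functions $X\mapsto d(z,X)$, $z\in Z$, and $X\mapsto\|f|_X\|$, $f\in Z^*$, are continuous.

**1.2. Lemma.** *a) The space $\mathcal S$ is Polish.*

*b) A base of neighborhoods of $X$ is formed by the sets*
$$\{X_1:\ d(x_i,X_1)<\varepsilon,\ \|g_j|_{X_1}\|<\varepsilon\ \text{ for all }i,j\},$$
*with finitely many $x_i\in X$ and $g_j\in X^\perp$.*

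*c) For a finite rank operator $S$ on $Z$, the function $X\mapsto\|S|_X\|$ is continuous.*

*d) The function $(X,v)\mapsto\|v|_X\|_\wedge$ is upper semicontinuous on $\mathcal S\times(Z^*\widehat\otimes_{p'}Y)$.*

*Proof.* a) By Beer's theorem [2], the nonempty closed subsets of a complete separable metric space form a Polish space under pointwise convergence of distance functions. In this topology $\mathcal S$ is closed: its members are the sets whose distance function is a seminorm vanishing on $X_0$. Also, each function $X\mapsto\|f|_X\|$ is lower semicontinuous in it.

A lower semicontinuous function has a $G_\delta$ graph. So, for a dense sequence $(f_i)$ in $Z^*$, the graph of $X\mapsto(\|f_i|_X\|)_i\in\mathbb R^{\mathbb N}$ is Polish. This graph is homeomorphic to $\mathcal S$ with our topology.

b) Let $(X_\alpha)$ be a net with $d(x,X_\alpha)\to0$ for $x\in X$ and $\|g|_{X_\alpha}\|\to0$ for $g\in X^\perp$. We have
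$$d(z,X)=\inf_{x\in X}\|z-x\|=\sup_{g\in B_{X^\perp}}|g(z)|,\qquad \|f|_X\|=\inf_{g\in X^\perp}\|f-g\|=\sup_{x\in B_X}|f(x)|.$$
The infima bound the upper limits of $d(z,X_\alpha)$ and $\|f|_{X_\alpha}\|$ from above, and the suprema bound their lower limits from below. Hence $X_\alpha\to X$.

c) The number $\|S|_X\|$ is the supremum of $\|f|_X\|$ over a fixed relatively compact set of functionals $f$.

d) By density it suffices to treat a fixed finite tensor $v$. Take a nearly optimal representation $v|_X=\sum h_i\otimes y_i$ in (2), and norm-preserving extensions $f_i\in Z^*$ of the $h_i$. Then $v-\sum f_i\otimes y_i$ is a finite sum $\sum g_j\otimes y'_j$ with $g_j\in X^\perp$. Its restriction to $X_1$ has norm at most $\sum\|g_j|_{X_1}\|\,\|y_j'\|$, which tends to zero as $X_1\to X$. ∎

Our space of examples is
$$\mathcal G=\{(X,u)\in\mathcal S\times(Z^*\widehat\otimes_{p'}Y):\ \liminf_n\|(u-b_n)|_X\|_\wedge=0\}.$$
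By 1.2 d) it is a $G_\delta$ set, hence completely metrizable. It is nonempty, since the limit in condition 2) extends to a tensor on $Z$.

**1.3. Lemma.** *For every compact $K:W\to Z$ we have $\|b_nK\|_\wedge\to0$. If $(X,u)\in\mathcal G$, then:*

*a) $uK=0$ in $W^*\widehat\otimes_{p'}Y$ for every compact $K:W\to X$;*

*b) $T\notin\overline{Y^*\otimes X}^{\,\tau_p}$.*

*Proof.* For $K$ of finite rank the first assertion follows from condition 1). The general case follows because $\|K-P_lK\|\to0$ and the $b_n$ are bounded.

Since $u|_X$ is the limit of a subsequence of $(b_n|_X)$, we get a). For the same reason, the $\tau_p$-continuous functional $U\mapsto\operatorname{trace}U(u|_X)$ equals $1$ at $T$, while its value at $y^*\otimes x$ is $\lim y^*(b_nx)=0$. ∎

Let $G\subset W^*$ be finite-dimensional. We say that $V:W\to Z$ *dominates* $G$ if
$$|g(w)|\le\|g\|\,\|Vw\|\qquad(g\in G,\ w\in W).$$
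In this case every operator $L$ on $W$ whose adjoint has range in $G$ satisfies
$$\|Lw\|\le\|L\|\,\|Vw\|.\tag4$$

**1.4. Lemma.** *If $W$ is a subspace of $Z$, then every finite-dimensional $G\subset W^*$ is dominated by a finite rank operator $V:W\to Z$ with $\|V\|\le5$.*

*Proof.* Choose norm one $g_1,\dots,g_d\in G$ whose absolutely convex hull contains $\frac12B_G$, and norm one extensions $f_i\in Z^*$. Take $n$ with $\sum\|f_i-f_iP_n\|\le1/4$, and a unit vector $a_i$ in the summand with number $n+i$. Put
$$Vw=4\Big(P_nw+\sum_if_i(w-P_nw)\,a_i\Big).$$
Then $\|V\|\le5$ and $|g_i(w)|\le\|P_nw\|+|f_i(w-P_nw)|\le\frac12\|Vw\|$. ∎

The next lemma is the main step of the construction.

**1.5. Lemma.** *Let $\mathcal U$ be a neighborhood of $(X,u)$ in $\mathcal G$, and let $K:W\to X$ be compact. For every sufficiently large $n$, with $A=P_nK$, there is a finite-dimensional $G\subset W^*$ containing $A^*Z^*$ with the following property. If a finite rank operator $V:W\to Z$ dominates $G$, and*
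$$X'=\{(x+Aw,Vw):\ x\in X,\ w\in W\}\subset Z\oplus Z,$$
*then for every sufficiently large $m$ there is $u_m$ with $(\sigma_mX',u_m)\in\mathcal U$. Moreover, for $\xi=(x+Aw,Vw)$,*
$$\|x\|\le(1+\|K\|)\|\xi\|.\tag5$$

*Proof.* We may assume that $\mathcal U$ is given by $x_i,g_j,\varepsilon$ as in 1.2 b), together with the condition $\|u_1-u\|_\wedge<\varepsilon$. We have $\|P_nK-K\|\to0$, $g_jK=0$, and $uK=0$ by 1.3. Hence, for large $n$,
$$\|g_jA\|<\varepsilon\ \text{ for all }j,\qquad\|uA\|_\wedge<\varepsilon.$$
The tensor $uA$ is finite. Choose a finite representation $uA=\sum h_l\otimes y_l$ for which the product in (2) is less than $\varepsilon$. Let $G$ be spanned by $A^*Z^*$ and the $h_l$.

Suppose that $V$ dominates $G$. The space $X'$ is closed, being the sum of $X\oplus0$ and a finite-dimensional space. By (4), $\|Aw\|\le\|K\|\,\|Vw\|\le\|K\|\,\|\xi\|$. This proves (5). It also shows that
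$$P\xi=x,\qquad A'\xi=Aw$$
are well defined bounded operators $P:X'\to X$ and $A':X'\to Z$. The operator $A'$ has finite rank, and $Q_1\xi=P\xi+A'\xi$.

By domination and the Hahn–Banach theorem, $h_l=k_lV$ for some $k_l\in Z^*$ with $\|k_l\|\le\|h_l\|$. Put
$$v=\sum k_l\otimes y_l,\qquad u'=uQ_1-vQ_2.$$
Then $\|v\|_\wedge<\varepsilon$. The finite tensors $uA'$ and $(vQ_2)|_{X'}$ generate the same operator $\xi\mapsto uAw$, so they are equal. Therefore $u'|_{X'}=(u|_X)P$ as tensors, and
$$(u'-b_sQ_1)|_{X'}=\big((u-b_s)|_X\big)P-b_sA'.$$
By 1.3, the norm of the right side has lower limit zero as $s\to\infty$. Recall that $b_s\sigma_m=b_sQ_1$ and $X_0\subset\sigma_mX'$. Thus $(\sigma_mX',u_m)\in\mathcal G$ for $u_m=u'\sigma_m^{-1}$.

It remains to check the conditions defining $\mathcal U$. For $\xi\in X'$ we have $|g_jQ_1\xi|=|g_jAw|\le\|g_jA\|\,\|\xi\|$. Hence
$$\begin{aligned}d(x_i,\sigma_mX')&\le\|x_i-\sigma_m(x_i,0)\|,\\ \|g_j|_{\sigma_mX'}\|&\le\|g_jA\|+\|g_j\sigma_m-g_jQ_1\|,\\ \|u_m-u\|_\wedge&\le\|v\|_\wedge+\|uQ_1-u\sigma_m\|_\wedge.\end{aligned}$$
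By (3) and the density of finite tensors, the right sides are less than $\varepsilon$ for large $m$. ∎

We also need a standard factorization; its second step goes back to Figiel [5].

**1.6. Lemma.** *Let $X\subset Z$, $R\in\operatorname{QN}_p(E,X)$ and $\delta>0$. Then $R=KR_1$, where $W$ is a subspace of $Z$, $R_1:E\to W$ satisfies $\pi_p(R_1)<\delta$, and $K:W\to X$ is compact. In particular, $\pi_p(R-P_nR)\to0$.*

*Proof.* With $\nu_i$ as in (1), choose positive $\lambda_i\to0$ such that $(\|\nu_i\|/\lambda_i)$ is still in $\ell_p$ (in $c_0$ if $p=\infty$). The operator $R_0y=(\nu_i(y)/\lambda_i)$ is $p$-summing. We have $R=K_0R_0$, where $K_0$ is defined on $\overline{R_0E}$. It is compact, since $\|K_0a\|\le\|(\lambda_ia_i)\|_p$.

Put $P_0=0$ and choose $0=n_0<n_1<\cdots$ with $\|K_0-P_{n_j}K_0\|\le4^{-j}$ for $j\ge1$. Let
$$\Gamma_j=P_{n_{j+1}}-P_{n_j},\qquad K_1=\sum_{j\ge0}2^j\Gamma_jK_0,\qquad\Lambda=\sum_{j\ge0}2^{-j}\Gamma_j.$$
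Then $\Lambda$ is compact and $\Lambda K_1=K_0$. Take $W=\Lambda^{-1}(X)$, $R_1=cK_1R_0$ and $K=c^{-1}\Lambda|_W$, with $c>0$ small. ∎

**1.7. Proposition.** *Let $E$ be a Banach space with $E^*=G_0\oplus H$, where $G_0$ is separable and $H$ has the bounded approximation property. Then the pairs $(X,u)$ for which*
$$\operatorname{QN}_p(E,X)=\overline{E^*\otimes X}^{\,\pi_p}$$
*form a residual subset of $\mathcal G$.*

*Proof.* Let $\mathcal D$ be a countable $\pi_p$-dense subset of $G_0\otimes Z$. For $S\in\mathcal D$ and rational $\varepsilon>0$ put
$$\mathcal O(S,\varepsilon)=\{(X,u)\in\mathcal G:\ \pi_p(S-F)<\varepsilon\text{ for some }F\in E^*\otimes X\}.$$
This set is open, because the finitely many vectors occurring in $F$ can be moved slightly into any subspace close enough to $X$.

We claim that $(X,u)\in\overline{\mathcal O(S,\varepsilon)}$ whenever some $R\in\operatorname{QN}_p(E,X)$ satisfies $\pi_p(S-R)<\varepsilon$. Choose $\delta>0$ with $\pi_p(S-R)+6\delta<\varepsilon$, and write $R=KR_1$ as in 1.6. Given a neighborhood $\mathcal U$, apply 1.5 with $n$ so large that $\pi_p(R-P_nR)<\delta$, and with $V$ from 1.4. The finite rank operator
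$$Fy=\sigma_m(AR_1y,VR_1y)$$
takes values in $\sigma_mX'$. For large $m$ we have $\sigma_m(P_nz,0)=P_nz$ for all $z$, so $\pi_p(F-R)<\delta+5\delta$. Thus $\mathcal U$ meets $\mathcal O(S,\varepsilon)$, as claimed.

The boundary of an open set is nowhere dense. Hence the pairs which lie on the boundary of no $\mathcal O(S,\varepsilon)$ form a residual set. Fix such a pair, and let $R\in\operatorname{QN}_p(E,X)$.

Suppose first that $R^*X^*\subset G_0$. Then $P_nR\in G_0\otimes Z$, so by 1.6 there is $S\in\mathcal D$ with $\pi_p(S-R)<\varepsilon$. Our pair lies in the closure of $\mathcal O(S,\varepsilon)$, and therefore in the set itself. So $R$ is within $2\varepsilon$ of $E^*\otimes X$, for every rational $\varepsilon>0$.

For general $R$ and an operator $\Theta$ in $E^*$, put $R_\Theta=R^{**}\Theta^*|_E$. This operator takes values in $X$, since $R$ is compact. It depends linearly on $\Theta$, and $R_\Theta^*=\Theta R^*$. Both sides of (1) extend to functions which are weak* continuous on bounded subsets of $E^{**}$. By Goldstine's theorem (1) holds for $R^{**}$. Consequently $R_\Theta\in\operatorname{QN}_p(E,X)$ and
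$$\pi_p(R_\Theta)\le\|(\|\Theta\nu_i\|)_i\|_p.\tag6$$

Let $\Theta_0$ be the projection onto $G_0$ along $H$. The first case applies to $R_{\Theta_0}$. The operator $I-\Theta_0$ is the pointwise limit of a bounded net of finite rank operators $\Theta_\alpha$. By (6), the finite rank operators $R_{\Theta_\alpha}$ converge in $\pi_p$ to $R-R_{\Theta_0}$. ∎

## § 2. Approximation of compact operators in one space

Now the domain of the operators varies together with their range. The approximating operator has to be defined on the vectors added in 1.5 as well. For this we enlarge the space by means of several powers of the given operator, and let the new operator act as a shift.

**2.1. Proposition.** *The pairs $(X,u)$ for which every compact operator $X\to X$ is a norm limit of finite rank operators form a residual subset of $\mathcal G$.*

*Proof.* Let $\mathcal D$ be a countable subset of $Z^*\otimes Z$, dense in the operator norm. For $q\in\mathbb N$ and $S\in\mathcal D$, let $\mathcal O(q,S)$ consist of those $(X,u)\in\mathcal G$ for which some $F\in Z^*\otimes X$ satisfies
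$$\|F|_X\|<23,\qquad\|(P_qF-S)|_X\|<4/q.\tag7$$
This set is open: move the vectors of $F$ as before, and use 1.2 c).

We claim that $(X,u)\in\overline{\mathcal O(q,S)}$ whenever there is a compact $R:X\to X$ with
$$\|R\|\le1/2,\qquad\|P_qR-S|_X\|<1/q.\tag8$$
Choose $k$ with $2^{-k}<1/q$. Let $W=X^k$ and
$$Kw=\sum_{j=1}^kR^jw_j.$$
Then $K$ is compact and $\|K\|\le1$. Given a neighborhood $\mathcal U$, apply 1.5 with $n\ge q$ so large that $\|S\|\,\|K-A\|<1/(2q)$. The finite rank operator
$$Lw=(P_qR-S)Kw-P_qR^{k+1}w_k+S(K-A)w$$
has norm less than $2/q$.

Choose a finite-dimensional $G_1\subset X^*$ such that $G_1^k$ contains both $G$ and $L^*Z^*$. By 1.4, $G_1$ is dominated by a finite rank operator $V_0:X\to Z$ with $\|V_0\|\le5$. Identify $Z^k$ isometrically with $Z$ and put
$$Vw=(V_0w_1,\dots,V_0w_k).$$
By Hölder's inequality, $V$ dominates $G_1^k$. Form $X'$ as in 1.5.

For $\xi=(x+Aw,Vw)\in X'$ define
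$$w'=(x,w_1,\dots,w_{k-1}),\qquad F'\xi=(Aw',Vw')\in X'.$$
By (5), $\|x\|\le2\|\xi\|$. Together with (4) this gives
$$\|Aw'\|\le\|Vw'\|\le5\|x\|+\|Vw\|\le11\|\xi\|.$$
So $F'$ is a well defined finite rank operator in $X'$, and $\|F'\|\le22$.

Next, $Kw'=Rx+RKw-R^{k+1}w_k$ and $P_qA=P_qK$. It follows that
$$P_qQ_1F'\xi-SQ_1\xi=(P_qR-S)x+Lw.$$
By (4), $\|Lw\|\le\|L\|\,\|\xi\|$. Hence
$$\|P_qQ_1F'-SQ_1|_{X'}\|\le2/q+\|L\|<4/q.$$
By (3), $P_q\sigma_m\to P_qQ_1$ and $S\sigma_m\to SQ_1$ in norm. For large $m$, therefore, any extension of $\sigma_mF'\sigma_m^{-1}$ to an element of $Z^*\otimes\sigma_mX'$ satisfies (7) on $\sigma_mX'$. Thus $\mathcal U$ meets $\mathcal O(q,S)$, and the claim is proved.

Now let $(X,u)$ lie on the boundary of no $\mathcal O(q,S)$; such pairs form a residual set. Let $R:X\to X$ be compact with $\|R\|\le1/2$. For each $q$, the operator $P_qR$ extends to a finite rank operator on $Z$, so some $S\in\mathcal D$ satisfies (8). Then $(X,u)\in\mathcal O(q,S)$. We obtain finite rank operators $F_q:X\to X$ with
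$$\|F_q\|<23,\qquad\|P_q(F_q-R)\|<5/q.$$
For every $f\in Z^*$,
$$\|f(F_q-R)\|\le5\|f\|/q+24\|f-fP_q\|\to0.$$

We finish with an argument of Kalton [7]. The map which sends $U$ to the function $(x^{**},x^*)\mapsto x^{**}(U^*x^*)$ embeds the compact operators in $X$ isometrically into $C(B_{X^{**}}\times B_{X^*})$, the balls carrying their weak* topologies. There $F_q\to R$ boundedly and pointwise, hence weakly. By Mazur's theorem, convex combinations of the $F_q$ converge to $R$ in norm. ∎

## § 3. Counterexamples

It remains to produce trace systems. The vectors $z_i$ below, and the idea of using transversal partitions, are due to Szankowski [13]. We give a version of the partitions which also serves for finite $p$.

Let $D_n=\{0,1\}^n$ be the set of words of length $n$. Let $(e_j,e_j^*)$ be a biorthogonal system in $Z_0$, indexed by the words of length at least $2$; it will be specified later. For a nonempty word $i$ put
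$$z_i=e_{i0}-e_{i1}+e_{i00}+e_{i01}+e_{i10}+e_{i11},\qquad z_i^*=\tfrac12(e^*_{i0}-e^*_{i1}).$$
Let $X_0$ be the closed span of the $z_i$, and put
$$\beta_n=2^{-n}\sum_{i\in D_n}z_i^*\otimes z_i.$$
Both $(z_i^*)$ and $(\frac14\sum_{a,b}e^*_{iab})$ are biorthogonal to $(z_i)$, so they agree on $X_0$. Consequently $\operatorname{trace}\beta_n=1$ and, for $n\ge3$,
$$(\beta_{n-1}-\beta_{n-2})|_{X_0}=2^{-n}\sum_{j\in D_n}e_j^*|_{X_0}\otimes y_j,\qquad y_{iab}=(-1)^bz_{ia}-z_i.$$
Here $y_{iab}=\sum_s\lambda_{ab,s}e_{is}$, where $s$ runs over the words of length $1$, $2$ or $3$. We have $|\lambda_{ab,s}|\le2$ and $\lambda_{ab,ab}=0$.

Assign to each word of length at least $2$ a *type* $t\in\{0,\dots,7\}$, which codes bijectively the parity of its length and its last two letters. Two words belong to the same *cell* if they have the same length and the same type $t$, and agree at all positions congruent to $t$ modulo $8$. Let $\Delta_n$ be the set of cells in $D_n$.

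Write $N=2^n$ and $M=2^{n/8}$. The signs $\lesssim$ and $\asymp$ hide constants independent of $n$. Thus $|\Delta_n|\asymp M$, and each cell in $D_n$ has $\asymp N/M$ words.

For $n\ge3$ we define two more partitions of $D_n$. In both, the words of one member have the same last three letters, and hence the same type $t$.

- In $\nabla_n^-$ they must also agree at all positions not congruent to $t$.
- In $\nabla_n^+$ they must instead agree at all positions congruent to $t$.

The remaining letters are free. If the words of a member $B$ end in $ab$, put $B^s=\{is:iab\in B\}$ for $s\ne ab$, and $B^{ab}=\varnothing$.

**3.1. Lemma.** *a) The partition $\nabla_n^-$ has $\asymp N/M$ members, each of size $\asymp M$. Each member meets every cell in at most one word. Each $B^s$ lies in one cell, and for fixed $s$ a cell meets $\lesssim N/M^2$ of the sets $B^s$.*

*b) The partition $\nabla_n^+$ has $\asymp M$ members. Each has size $\asymp N/M$ and lies in one cell. Each $B^s$ meets every cell in $\lesssim N/M^2$ words.*

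*Proof.* Each residue class contains $n/8+O(1)$ positions. The statements about the members themselves follow from this and the definitions.

For $s\ne ab$, all words of $B^s$ have one type $t'$. We have $t'\ne t$, because either the parity or the last two letters have changed. In a), the words of $B^s$ vary only at positions congruent to $t$, so they lie in one cell. For fixed $s$ a word lies in at most four sets $B^s$, which gives the bound $N/M^2$. In b), the words of $B^s$ in a given cell agree on two different residue classes of positions. ∎

Let $\epsilon_j$ be independent random signs, and put
$$\varphi_B=\sum_{j\in B}\epsilon_je_j^*|_{X_0},\qquad y_B=\sum_{j\in B}\epsilon_jy_j.$$
The vector $y_B$ is a sum of at most $14$ vectors, supported on the sets $B^s$, with coefficients of modulus at most $2$. For either partition,
$$(\beta_{n-1}-\beta_{n-2})|_{X_0}=\frac1N\sum_B\mathbb E\,\varphi_B\otimes y_B.\tag9$$

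**3.2. Theorem.** *Each of the spaces $c_0$ and $\ell_r$, $1<r<\infty$, $r\ne2$, has a subspace $X$ such that:*

1) *every compact operator $X\to X$ is a norm limit of finite rank operators;*

2) *$X$ fails the approximation property, and even the compact approximation property.*

*Given a Banach space $E$ with separable dual, one can also arrange that every compact operator $E\to X$ is a norm limit of finite rank operators.*

*Proof.* Let $p=\infty$, and take $r=\infty$ in the case of $c_0$. Let $Z_0$ be the $\ell_r$-sum of the spaces $\ell_2(C)$ over all cells $C$, with unit vectors $e_j$. Put $Y=X_0$, $T=\operatorname{id}$ and $b_n=\beta_n$. Then $\|b_n\|_\wedge\le6$, and $b_nx$ depends only on the coordinates of $x$ in $D_{n+1}$. So conditions 1) and 3) of 1.1 hold.

If $r<2$, use $\nabla_n^-$. By 3.1, $\|\varphi_B\|\lesssim M^{1/r'}$ and $\|y_B\|\lesssim M^{1/2}$. The norm of (9) is therefore
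$$\lesssim\frac1N\cdot\frac NM\cdot M^{1/r'+1/2}=M^{1/2-1/r}.$$
If $r>2$, use $\nabla_n^+$. Now $\|\varphi_B\|\lesssim(N/M)^{1/2}$ and $\|y_B\|\lesssim M^{1/r}(N/M^2)^{1/2}$. The norm of (9) is
$$\lesssim\frac MN\Big(\frac NM\Big)^{1/2}M^{1/r}\Big(\frac N{M^2}\Big)^{1/2}=M^{1/r-1/2}.$$
In both cases the bounds are summable in $n$, so we have a trace system.

By Baire's theorem, some $(X,u)\in\mathcal G$ belongs to the residual sets of both 1.7 and 2.1. By 1.3 b), the inclusion $X_0\to X$ is not a limit of finite rank operators uniformly on compact sets. Hence $X$ fails the approximation property. In view of 1), it fails the compact approximation property too.

Finally, $Z$ is an $\ell_r$-sum of finite-dimensional Hilbert spaces, so it embeds isomorphically into $\ell_r$ (into $c_0$ if $r=\infty$). All the stated properties are invariant under isomorphisms. ∎

For finite $p$ we need a domain whose dual splits as in 1.7. Let $1\le p<\infty$ and $r=\max(p,p')$. For $n\ge2$ give
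$$\Omega_n=\Delta_n\times\{-1,1\}^{D_n}$$
the uniform probability. Let $(\Omega,\mu)$ be the product of these spaces, and let $Z_0$ be the $\ell_r$-sum of the spaces $L_p(\Omega_n)$. Denote by $\mathbb E_n$ the conditional expectation with respect to the $n$-th coordinate alone, and put
$$\widetilde Tf=\Big(\mathbb E_nf-\int f\,d\mu\Big)_{n\ge2}\qquad(f\in C(\Omega)).$$

**3.3. Lemma.** *The operator $\widetilde T:C(\Omega)\to Z_0$ is $p$-summing. If a subspace $Y\subset C(\Omega)$ contains $\ker\widetilde T$, then $Y^*$ is the direct sum of a separable space and an $L_1$-space.*

*Proof.* The formula for $\widetilde T$ defines operators $L_1\to\ell_\infty(L_1)$, $L_2\to\ell_2(L_2)$ and $L_\infty\to\ell_\infty(L_\infty)$ of norm at most $2$ on the functions of any given finite set of coordinates. In the middle case this follows from orthogonality. Interpolation gives $\|\widetilde Tf\|\le2\|f\|_{L_p(\mu)}$ for these functions. By density, $\widetilde T$ maps $C(\Omega)$ into $Z_0$ with the same estimate. Hence it is $p$-summing.

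Let a measure $\nu$ annihilate $\ker\widetilde T$, and let $h_n$ be the density of its $n$-th marginal. Since $1\in\ker\widetilde T$, the $h_n$ are independent functions of mean zero on $(\Omega,\mu)$. If $f$ depends only on the coordinates $n\le l$, then
$$f-\sum_{n\le l}\Big(\mathbb E_nf-\int f\,d\mu\Big)\in\ker\widetilde T.$$
So $\int f\,d\nu=\int fs_l\,d\mu$, where $s_l=\sum_{n\le l}h_n$. In particular $\|s_l\|_1\le\|\nu\|$.

By the Marcinkiewicz–Zygmund inequalities, the $L_1$-norm of any finite sum of the $h_n$ is equivalent to that of the corresponding square function. Monotone convergence gives $(\sum|h_n|^2)^{1/2}\in L_1$. Dominated convergence then shows that $(s_l)$ is Cauchy in $L_1$. Thus $\nu\in L_1(\mu)$.

We have proved that $Y^\perp\subset L_1(\mu)$. Therefore $Y^*=(L_1(\mu)/Y^\perp)\oplus H$, where $H$ is the $L_1$-space of measures singular to $\mu$. ∎

**3.4. Theorem.** *For every $p\in[1,\infty)$, $p\ne2$, there are separable Banach spaces $Y$ and $X$ with*
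$$\operatorname{QN}_p(Y,X)=\overline{Y^*\otimes X}^{\,\pi_p},\qquad\Pi_p(Y,X)\ne\overline{Y^*\otimes X}^{\,\tau_p}.$$
*The space $X$ is uniformly convex if $p>1$, and is a subspace of $\ell_p$ if $p>2$. Given a Banach space $E$ with separable dual, one can also arrange that $\operatorname{QN}_p(E,X)=\overline{E^*\otimes X}^{\,\pi_p}$.*

*Proof.* For $j\in D_n$ define $e_j\in L_p(\Omega_n)\subset Z_0$ and $e_j^*\in Z_0^*$ by
$$e_j(C,\theta)=1_C(j)\,\theta_j,\qquad e_j^*(x)=|\Delta_n|\int_{\Omega_n}x_ne_j.$$
This system is biorthogonal, and $\|e_j^*\|=|\Delta_n|^{1/p}\asymp M^{1/p}$. Khintchine's inequality gives
$$\Big\|\sum_{j\in D_n}c_je_j\Big\|\asymp M^{-1/p}\Big(\sum_{C\in\Delta_n}\Big(\sum_{j\in C}|c_j|^2\Big)^{p/2}\Big)^{1/p}.\tag{10}$$

Let $Je_j\in C(\Omega)$ be $e_j$ regarded as a function of the $n$-th coordinate. Extend $J$ linearly to the algebraic span of the $e_j$; there $\widetilde TJ=\operatorname{id}$. Put
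$$Y=\widetilde T^{-1}(X_0),\qquad T=\widetilde T|_Y,\qquad b_n=2^{-n}\sum_{i\in D_n}z_i^*\otimes Jz_i.$$
Then $\operatorname{trace}Tb_n=1$.

For vectors in $Y$, the supremum in (2) may be taken over the point evaluations. At a given $\omega\in\Omega$, the function $Je_j$ has modulus $1$ for the words $j$ of one cell of each length, and vanishes for all other words. Hence
$$\|b_n\|_\wedge\lesssim\frac1N\cdot N^{1/p'}M^{1/p}\cdot(N/M)^{1/p}=1.$$
Since $b_nx$ depends only on $x_{n+1}$, condition 1) of 1.1 holds.

To check condition 2), apply $J$ to the second factor in (9), and split each probability weight $\alpha$ as $\alpha^{1/p'}\alpha^{1/p}$. With $\nabla$ denoting the partition used,
$$\|(b_{n-1}-b_{n-2})|_{X_0}\|_\wedge\le\frac1N\,|\nabla|^{1/p'}\max_{B,\epsilon}\|\varphi_B\|\cdot\sup_\omega\Big(\sum_B\mathbb E|Jy_B(\omega)|^p\Big)^{1/p}.\tag{11}$$
By Khintchine's inequality, the last factor is
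$$\lesssim\max_s\max_C\Big(\sum_B|B^s\cap C|^{p/2}\Big)^{1/p},$$
where $C$ runs over the cells. The $n$-th coordinate of any vector of $X_0$ lies in the span of the $e_j$, $j\in D_n$, so $\|\varphi_B\|$ can be estimated from (10).

If $p<2$, use $\nabla_n^-$. Then $\|\varphi_B\|\lesssim M^{1/p}M^{1/p'}=M$. By 3.1 a), the right side of (11) is
$$\lesssim\frac1N\Big(\frac NM\Big)^{1/p'}M\Big(\frac N{M^2}\Big)^{1/p}M^{1/2}=M^{1/2-1/p}.$$
If $p>2$, use $\nabla_n^+$. Then $\|\varphi_B\|\lesssim M^{1/p}(N/M)^{1/2}$. By 3.1 b), the right side of (11) is
$$\lesssim\frac1N\,M^{1/p'}M^{1/p}\Big(\frac NM\Big)^{1/2}M^{1/p}\Big(\frac N{M^2}\Big)^{1/2}=M^{1/p-1/2}.$$
These bounds are summable, so we have a trace system.

Every $L_1$-space has the metric approximation property. By 3.3, Proposition 1.7 applies to $Y$ as well as to $E$. Take $(X,u)$ in both residual sets and use 1.3 b). The remaining assertions hold because $Z$ is an $\ell_r$-sum of finite-dimensional $L_p$-spaces. ∎

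**3.5. Corollary.** *Let $1\le p\le\infty$. Then (N) implies (T) for every pair of Banach spaces if and only if $p=2$.*

*Proof.* For $p\ne2$ use 3.2 and 3.4. For $p=2$, the compact operator $K_0$ in the proof of 1.6 is defined on a Hilbert space, so it is approximable; this step does not require $X\subset Z$. Thus (N) holds for all pairs, and then so does (T), by [10], 1.8. ∎

**3.6. Remark.** In contrast with 3.2, the space $Y$ in 3.4 can be neither reflexive nor have a separable dual. For such $Y$ and $p<\infty$ one has $\Pi_p(Y,X)=\operatorname{QN}_p(Y,X)$ (Persson [9]), so (N) implies (T).

**3.7. Remark.** For $p\ne2$, the last assertions of 3.2 and 3.4 show that no single space $E$ with separable dual can replace "every $Y$" in the hypothesis of [10], 1.8. This should be compared with Johnson's separable space [6], whose dual contains a complemented copy of the dual of every separable space.

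**3.8. Remark.** The arguments above do not decide whether the space in 3.2 can be found inside $\ell_1$, or whether one can take $Y=X$ in 3.4.
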